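\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\num}{\mathsf{n}}
\newcommand{\den}{\mathsf{d}}
\numberwithin{equation}{section}

\title[The Jones unknot problem for arborescent knots]{On a degree two surgery formula and the Jones unknot problem for arborescent knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Jones polynomial detects the unknot among arborescent knots. We give a surgery formula for the second order term of the Jones polynomial at $t=-1$, modeled on the one for the degree two part of the LMO invariant, and show that this term is negative for every non-trivial arborescent knot of determinant one.
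\end{abstract}

\maketitle

\section{Introduction}

For a link $L$ in $S^{3}$, let $V_L(t)$ be its Jones polynomial, normalized to be $1$ on the unknot, and let $\det L=|V_L(-1)|$. For tangles with four endpoints, we write $T_1+T_2$ for the horizontal sum, and $\num(T)$ and $\den(T)$ for the numerator and the denominator closures. We denote the rational tangle of fraction $r$ by $R_r$.

A tangle is \emph{algebraic} if it is built from $R_0$ and the crossings $R_{\pm1}$ by sums and rotations by $90^{\circ}$. The closures of algebraic tangles are the \emph{arborescent} links, also called algebraic links in the sense of Conway \cite{co,bs}. They include two-bridge, pretzel and Montesinos links, as well as the Conway and the Kinoshita--Terasaka knots.

The Jones unknot problem \cite{jo}, \cite[Problem 1.88]{kir} asks whether $V_K(t)=1$ forces a knot $K$ to be trivial. The answer is affirmative for alternating knots \cite{ka,mur,th}, for adequate knots \cite{lt}, and more generally for semiadequate knots, which include the Montesinos knots \cite{lt,st}. It has also been verified up to 24 crossings \cite{ts}. For links the corresponding statement is false \cite{ekt}.

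The proofs for these infinite classes examine the extreme coefficients of $V_K$. For a general arborescent diagram the extreme terms of the state sum can cancel, and to our knowledge the problem has remained open for arborescent knots. They are a natural place to look for a counterexample, since their Kauffman brackets obey a simple recursion. Indeed, Eliahou and Fromentin \cite{ef} used algebraic tangles to construct, for every $k$, a non-trivial knot with $V_K\equiv 1 \pmod{2^{k}}$.

In this paper we settle the problem for arborescent knots.

\begin{theorem}
\label{theorem:main}
If $K$ is an arborescent knot and $V_K(t)=\pm t^{k}$ for some $k$, then $K$ is the unknot.
\end{theorem}

Our method comes from Ito's work on Dehn surgery \cite{it}. The Casson--Walker invariant is the degree one part of the LMO invariant. Ito's idea is to go one degree further, where the rational surgery formula of Bar-Natan and Lawrence \cite{bl} is still completely explicit. He obtained
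\begin{equation}
\label{eqn:Ito}
\lambda_2(S^{3}(K,p/q))=\frac{7a_2^{2}-a_2-10a_4}{8}\,\frac{q^{2}}{p^{2}}-v_3\frac{q}{p}+\frac{a_2}{48}\Bigl(1-\frac1{p^{2}}\Bigr)+\lambda_2(L(p,q)),
\end{equation}
where $a_2,a_4$ are coefficients of the Conway polynomial of $K$ and $v_3$ is a finite type invariant of degree three. This gives constraints in cases where the degree one part gives none.

We carry this idea over to the Jones polynomial by means of the double branched cover, in which a rational tangle replacement becomes a Dehn surgery. For a link with $\det L\neq0$, write
\[
\log\frac{V_L(-e^{h})}{V_L(-1)}=c(L)\,h+w(L)\,h^{2}+\cdots .
\]
By a theorem of Mullins \cite{mul}, $c(L)$ is the Casson--Walker invariant of the double branched cover, up to a constant factor and a signature term. So we take $w(L)$ as the counterpart of $\lambda_2$. It is not an invariant of the cover (see Remark \ref{remark:examples}), and we have to prove its properties directly. Nevertheless it satisfies a formula of exactly the shape (\ref{eqn:Ito}).

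\begin{theorem}[Surgery formula for $w$]
\label{theorem:surgery}
Let $T$ be an algebraic tangle with $\det\num(T)=0$ and $\det\den(T)=1$. For non-zero coprime integers $p,q$,
\[
w\bigl(\num(T+R_{p/q})\bigr)=-\frac{a(T)^{2}-a(T)}{2}\,\frac{q^{2}}{p^{2}}+b(T)\frac{q}{p}-\frac{a(T)}{2}\Bigl(1-\frac1{p^{2}}\Bigr)+w\bigl(\num(R_{p/q})\bigr)+w\bigl(\den(T)\bigr).
\]
\end{theorem}

Here $a(T)$ and $b(T)$ are rational numbers defined in Section \ref{section:bracket}, and $a(T)$ plays the role of $12a_2$. The formula is a special case of Proposition \ref{prop:sum}, which allows several surgeries at once.

The Casson invariant is additive under splicing of homology spheres. Massuyeau and Moussard \cite{mm} observed that additivity fails in the next degree. For $w$ the defect is a single product.

\begin{theorem}[Splicing formula for $w$]
\label{theorem:splice}
Let $T_1,T_2$ be algebraic tangles with $\det\num(T_1)=\det\den(T_2)=0$ and $\det\den(T_1)=\det\num(T_2)=1$. Then
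\[
w\bigl(\num(T_1+T_2)\bigr)=w\bigl(\den(T_1)\bigr)+w\bigl(\num(T_2)\bigr)-a(T_1)\,a(T_2).
\]
\end{theorem}

The point is that both factors $a(T_i)$ are non-negative, so the defects can never cancel. The surgery formula shows that the basic pieces, which are Montesinos knots, contribute with the same sign. This leads to the following sharp inequality.

\begin{theorem}
\label{theorem:negative}
Let $K$ be a non-trivial arborescent knot with $\det K=1$. Then $w(K)\leq-24$, or equivalently,
\[
V_K''(-1)\leq V_K'(-1)^{2}+V_K'(-1)-48 .
\]
Equality holds if and only if $K$ is the $(3,5)$-torus knot or its mirror image.
\end{theorem}

Thus three numbers, $V_K(-1)$, $V_K'(-1)$ and $V_K''(-1)$, decide whether an arborescent knot is trivial.

The Jones unknot problem is closely tied to the question of whether the Kauffman bracket recognizes rational tangles \cite{si}. We answer this for algebraic tangles.

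\begin{corollary}
\label{corollary:tangle}
If an algebraic tangle $T$ has the same Kauffman bracket as a rational tangle $R$, up to a factor $\pm A^{k}$, then $T$ is isotopic to $R$.
\end{corollary}

We do not resolve the Jones unknot problem for general knots. The non-negativity of $a(T)$ is proved by induction over the algebraic structure of $T$, and we have no substitute for it outside this class.

\section{Kauffman brackets of tangles and a formula for sums}
\label{section:bracket}

In this section we fix conventions and expand the Kauffman bracket at $t=-1$. The vector formalism for brackets of tangles is standard; see \cite{ekt,kr}. For rational tangles we refer to \cite{co,kl}.

\subsection{Algebraic tangles}

Tangles may have closed components, and are taken up to isotopy fixing the boundary. The tangle $R_0$ consists of two horizontal arcs and $R_\infty$ of two vertical arcs. Let $\rho T$ be the rotation of $T$ by $90^{\circ}$. Then
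\[
\den(T)=\num(\rho T)=\num(T+R_\infty),\qquad \num(T)=\num(T+R_0).
\]

Let $G$ be the group of operations on tangles generated by $\rho$ and $T\mapsto T+R_1$. It contains $T\mapsto R_1+T$, which is the conjugate of the second generator by $\rho^{2}$. The \emph{rational tangles} form the $G$-orbit of $R_0$. By Conway's theorem they are classified by their fractions $r\in\Q\cup\{\infty\}$, with $R_r+R_1=R_{r+1}$ and $\rho R_r=R_{-1/r}$. For $k\in\Z$ the tangle $R_k$ is a horizontal twist, so $\den(R_k)$ is the unknot.

We say that a rational tangle has \emph{length} $1$. If $T_1,T_2$ have lengths $n_1,n_2$ and $g\in G$, we say that $g(T_1+T_2)$ has length $n_1+n_2$. Every algebraic tangle has some length, not necessarily unique, and $G$ preserves lengths. A link has \emph{size} $n$ if it equals $\num(T_1+T_2)$ for tangles whose lengths add up to $n$. Every arborescent link has some size $n\geq2$.

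Regarding diagrams as drawn on $S^{2}$, we see that
\begin{gather}
\label{eqn:swap}
\num(T_1+T_2)=\num(T_2+T_1)=\num(\rho T_1+\rho^{-1}T_2),\\
\label{eqn:twist}
\num(T_1+T_2)=\num\bigl((T_1+R_{k})+(R_{-k}+T_2)\bigr)\qquad(k\in\Z).
\end{gather}
Hence for each $g\in G$ there is $g'\in G$ such that
\begin{equation}
\label{eqn:transfer}
\num(T_1+T_2)=\num(gT_1+g'T_2).
\end{equation}

\begin{lemma}
\label{lemma:shape}
Let $L$ be a link of size $n$.
\begin{enumerate}
\item[(i)] If $n=2$, then $L=\den(R)$ for a rational tangle $R$.
\item[(ii)] If $n=3$, then $L=\num(R_{r_1}+R_{r_2}+R_{r_3})$ for some $r_1,r_2,r_3$.
\item[(iii)] If $n\geq4$, then $L=\num(T_1+T_2)$, where $T_1,T_2$ have lengths $n_1,n_2\geq2$ with $n_1+n_2=n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use (\ref{eqn:transfer}) to turn one of the two rational tangles into $R_\infty$.

Let $n\geq3$. If both given tangles have length at least $2$, we are in case (iii). Otherwise, by (\ref{eqn:swap}) and (\ref{eqn:transfer}), $L=\num(S_1+S_2+R)$, where $R$ is rational and the lengths of $S_1,S_2$ add up to $n-1$. This proves (ii). If $n\geq4$, some $S_i$ has length at least $2$. We use $L=\num(S_1+(S_2+R))$ if $i=1$, and $L=\num(S_2+(R+S_1))$ if $i=2$.
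\end{proof}

\subsection{The bracket near $t=-1$}

The Kauffman bracket of a tangle diagram is $\langle T\rangle=f\langle R_0\rangle+g\langle R_\infty\rangle$ with $f,g\in\Z[A^{\pm1}]$. Our convention is $\langle R_1\rangle=A\langle R_0\rangle+A^{-1}\langle R_\infty\rangle$, and a closed loop contributes $\delta=-A^{2}-A^{-2}$. We substitute
\[
A=e^{\pi i/4}e^{-h/4},\qquad\text{so that}\qquad t=A^{-4}=-e^{h},\quad \delta=i\eta,\quad \eta:=e^{h/2}-e^{-h/2}.
\]
We write $\doteq$ for equality up to a factor $\zeta e^{ch}$ with $\zeta^{8}=1$ and $c\in\Q$. The vector
\[
[T]=(N,D):=(ig,f)\in\C[[h]]^{2}
\]
is an isotopy invariant up to $\doteq$.

The bracket of a sum has coefficients $f_1f_2$ and $f_1g_2+g_1f_2+\delta g_1g_2$, and $\rho$ exchanges $f$ and $g$. The closure $\num(T)$ has bracket $\delta f+g$. Therefore
\begin{gather}
\notag [R_0]\doteq(0,1),\qquad [R_{\pm1}]\doteq(\pm e^{\pm h/2},1),\qquad [\rho T]\doteq(-D,N),\\
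\label{eqn:sum}
[T_1+T_2]\doteq(N_1D_2+N_2D_1+\eta N_1N_2,\ D_1D_2),\\
\label{eqn:closure}
V_{\num(T)}(-e^{h})\doteq N-\eta D,\qquad V_{\den(T)}(-e^{h})\doteq D+\eta N .
\end{gather}

It follows that for an algebraic tangle we can take $N,D\in\Q[[h]]$ with integer constant terms
\[
(\beta,\alpha):=(N(0),D(0)).
\]
We always make such a choice, which is unique up to a factor $\pm e^{ch}$. By (\ref{eqn:closure}), $\det\num(T)=|\beta|$ and $\det\den(T)=|\alpha|$. The pair of a sum is
\begin{equation}
\label{eqn:pair}
(\beta,\alpha)=(\beta_1\alpha_2+\beta_2\alpha_1,\ \alpha_1\alpha_2).
\end{equation}

We call $T$ \emph{primitive} if $\gcd(\beta,\alpha)=1$. The generators of $G$ act on the pair by $(\beta,\alpha)\mapsto(-\alpha,\beta)$ and $(\beta+\alpha,\alpha)$. So $G$ acts transitively on the coprime pairs up to sign, and a rational tangle is primitive with fraction $\beta/\alpha$. Recall also that a link with odd determinant is a knot.

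For a power series $\varphi=\varphi_0+\varphi_1h+\varphi_2h^{2}+\cdots$ with $\varphi_0\neq0$, put
\[
w(\varphi)=\frac{\varphi_2}{\varphi_0}-\frac{\varphi_1^{2}}{2\varphi_0^{2}},
\]
the coefficient of $h^{2}$ in $\log(\varphi/\varphi_0)$. It is additive under products and unchanged under $\doteq$. By definition $w(L)=w(V_L(-e^{h}))$.

\subsection{The invariant $a(T)$}

For an algebraic tangle $T$ we define
\[
a(T)=\Bigl(\frac{dN}{dh}D-N\frac{dD}{dh}\Bigr)\Big|_{h=0}+\frac{1-\alpha^{2}-\beta^{2}}{2}.
\]
This does not depend on the choice of $(N,D)$.

\begin{lemma}
\label{lemma:a}
For algebraic tangles $T_1,T_2$,
\begin{equation}
\label{eqn:a}
a(T_1+T_2)=\alpha_2^{2}\,a(T_1)+\alpha_1^{2}\,a(T_2)+\frac{(\alpha_1^{2}-1)(\alpha_2^{2}-1)}{2}.
\end{equation}
Moreover, $a$ is $G$-invariant and vanishes on rational tangles.
\end{lemma}

\begin{proof}
Let $W$, $W_1$, $W_2$ be the first terms in the definitions of $a(T_1+T_2)$, $a(T_1)$, $a(T_2)$. Since $\eta=h+O(h^{3})$, differentiating (\ref{eqn:sum}) gives
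\[
W=\alpha_2^{2}W_1+\alpha_1^{2}W_2+\alpha_1\alpha_2\beta_1\beta_2 .
\]
Together with (\ref{eqn:pair}) this yields
\[
a(T_1+T_2)=\alpha_2^{2}W_1+\alpha_1^{2}W_2+\tfrac12\bigl(1-\alpha_1^{2}\alpha_2^{2}-\beta_1^{2}\alpha_2^{2}-\beta_2^{2}\alpha_1^{2}\bigr).
\]
Substituting $W_i=a(T_i)-\frac12(1-\alpha_i^{2}-\beta_i^{2})$, we get (\ref{eqn:a}).

Directly from the definition, $a(\rho T)=a(T)$ and $a(R_0)=a(R_{\pm1})=0$. Then (\ref{eqn:a}) gives $a(T+R_{\pm1})=a(T)$.
\end{proof}

\subsection{A formula for sums}

For an algebraic tangle $T$ with $\alpha\neq0$, put
\[
x(T)=\frac1h\log\Bigl(1+\eta\frac{N}{D}\Bigr)=x_0(T)+x_1(T)h+x_2(T)h^{2}+\cdots .
\]
By (\ref{eqn:sum}), $1+\eta N/D$ is multiplicative under sums, so $x$ is additive. In particular $x(R_k)=k$ for $k\in\Z$. Expanding $x=N/D-\frac h2(N/D)^{2}+O(h^{2})$, we find
\begin{equation}
\label{eqn:x01}
x_0(T)=\frac\beta\alpha,\qquad x_1(T)=\frac{a(T)}{\alpha^{2}}+\frac12\Bigl(1-\frac1{\alpha^{2}}\Bigr).
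\end{equation}
When $(\beta,\alpha)=\pm(0,1)$ we set $b(T)=x_2(T)$.

We will twice use the following computation. If $y=y_0+y_1h+y_2h^{2}+\cdots$ with $y_0\neq0$, then
\[
\frac{e^{hy}-1}{\eta}=e^{hy/2}\,\frac{\sinh(hy/2)}{\sinh(h/2)}=e^{hy/2}\,y\,\Bigl(1+\frac{y^{2}-1}{24}h^{2}+O(h^{4})\Bigr),
\]
and hence
\begin{equation}
\label{eqn:basic}
w\Bigl(\frac{e^{hy}-1}{\eta}\Bigr)=\frac{y_1}{2}+\frac{y_2}{y_0}-\frac{y_1^{2}}{2y_0^{2}}+\frac{y_0^{2}-1}{24}.
\end{equation}

\begin{proposition}
\label{prop:sum}
Let $T_1,\dots,T_k$ $(k\geq1)$ be algebraic tangles with all $\alpha_i\neq0$. Put
\[
X_0=\sum_i x_0(T_i),\qquad E=\sum_i x_1(T_i)-1,\qquad X_2=\sum_i x_2(T_i).
\]
Then $L=\num(T_1+\dots+T_k)$ has determinant $|X_0\,\alpha_1\cdots\alpha_k|$. If $X_0\neq0$, then
\[
w(L)=\sum_{i}w\bigl(\den(T_i)\bigr)-\frac{E^{2}}{2X_0^{2}}+\frac{X_2}{X_0}-\frac E2+\frac{X_0^{2}-1}{24}.
\]
\end{proposition}

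\begin{proof}
Let $X=\sum_i x(T_i)$ and $\kappa=1+\eta^{2}$, so that $\log\kappa=h^{2}+O(h^{4})$. Put
\[
y=X-h^{-1}\log\kappa=X_0+Eh+X_2h^{2}+O(h^{3}).
\]
By (\ref{eqn:sum}) and (\ref{eqn:closure}),
\[
V_L(-e^{h})\doteq D_1\cdots D_k\Bigl(\frac{e^{hX}-1}{\eta}-\eta\Bigr)=D_1\cdots D_k\cdot\kappa\cdot\frac{e^{hy}-1}{\eta}.
\]
Setting $h=0$ gives the determinant.

Since $V_{\den(T_i)}(-e^{h})\doteq D_ie^{hx(T_i)}$, we have $w(D_i)=w(\den(T_i))-x_1(T_i)$. Also $w(\kappa)=1$. So the factors $D_1,\dots,D_k,\kappa$ contribute $\sum_iw(\den(T_i))-E$ to $w(L)$. The last factor is evaluated by (\ref{eqn:basic}).
\end{proof}

\section{Proof of Theorems}

We begin with the two formulas for $w$.

\begin{proof}[Proof of Theorem \ref{theorem:surgery}]
Apply Proposition \ref{prop:sum} to the pair $T,R_{p/q}$ and to $R_{p/q}$ alone. In both cases $X_0=p/q$. By (\ref{eqn:x01}) and Lemma \ref{lemma:a}, the two values of $E$ are $a(T)+E_0$ and $E_0$, where $E_0=-\frac12(1+q^{-2})$. Subtracting, we obtain
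\[
w\bigl(\num(T+R_{p/q})\bigr)-w\bigl(\num(R_{p/q})\bigr)=w\bigl(\den(T)\bigr)-\frac{a(T)^{2}+2a(T)E_0}{2}\,\frac{q^{2}}{p^{2}}+b(T)\frac qp-\frac{a(T)}2 .
\]
Inserting the value of $E_0$ gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:splice}]
We may take $(\beta_1,\alpha_1)=(0,1)$ and $(\beta_2,\alpha_2)=(1,0)$. Put $u_1=N_1/D_1$ and $u_2=-D_2/N_2$. By the definition of $a$, we have $u_i=a(T_i)h+O(h^{2})$. By (\ref{eqn:sum}) and (\ref{eqn:closure}),
\begin{align*}
V_{\num(T_1+T_2)}(-e^{h})&\doteq D_1N_2\,(1+\eta u_1+\eta u_2-u_1u_2),\\
V_{\den(T_1)}(-e^{h})&\doteq D_1(1+\eta u_1),\\
V_{\num(T_2)}(-e^{h})&\doteq N_2(1+\eta u_2).
\end{align*}
The first right-hand side, divided by the product of the other two, is $1-a(T_1)a(T_2)h^{2}+O(h^{3})$.
\end{proof}

Next we determine the sign of $a(T)$. We call $T$ a \emph{locally knotted} $R_r$ if it is obtained by tying knots $J$ and $J'$, possibly trivial, locally into the two strings of $R_r$. In this case
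\[
[T]\doteq V_J(-e^{h})\,V_{J'}(-e^{h})\,[R_r],
\]
so $r=\beta/\alpha$.

\begin{proposition}
\label{prop:positive}
Let $T$ be a primitive algebraic tangle. Then either $a(T)\geq12$, or $a(T)=0$ and $T$ is a locally knotted $R_{\beta/\alpha}$.
\end{proposition}

\begin{proof}
We use induction on the length. Length one is covered by Lemma \ref{lemma:a}. The assertion is $G$-invariant, so we may assume $T=T_1+T_2$ with $T_1,T_2$ shorter. By (\ref{eqn:pair}), both $T_i$ are primitive and $\gcd(\alpha_1,\alpha_2)=1$.

Suppose first that $\alpha_1\alpha_2\neq0$. By induction, each of the first two terms on the right of (\ref{eqn:a}) is zero or at least $12$. The third term is zero if some $|\alpha_i|=1$. Otherwise it is at least $(2^{2}-1)(3^{2}-1)/2=12$, by coprimality. Hence $a(T)\geq12$ unless all three terms vanish. If they do, then $T_1$ and $T_2$ are locally knotted rational tangles, and one of the two fractions is an integer. Adding an integer tangle on either side is an operation in $G$, so $T$ is a locally knotted rational tangle.

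Now suppose that $\alpha_1=0$; the case $\alpha_2=0$ is symmetric. Then $|\alpha_2|=1$, and (\ref{eqn:a}) reads $a(T)=a(T_1)$. If this is less than $12$, then it is zero and $T_1$ is a locally knotted $R_\infty$. The tangle $T_1+T_2$ is then obtained from $T_1$ by taking the connected sum of its right string with $\den(T_2)$. The link $\den(T_2)$ has determinant one, so it is a knot. Thus $T$ is a locally knotted $R_\infty$.
\end{proof}

The base of our induction is the following.

\begin{proposition}
\label{prop:Montesinos}
Let $K$ be a knot of size $2$ or $3$ with $\det K=1$. Then one of the following holds.
\begin{enumerate}
\item[(a)] $K$ is the unknot, and $w(K)=0$.
\item[(b)] $K$ is the $(3,5)$-torus knot or its mirror image, and $w(K)=-24$.
\item[(c)] $w(K)<-24$.
\end{enumerate}
\end{proposition}

\begin{proof}
If the size is $2$, then $K=\den(R)$ by Lemma \ref{lemma:shape}. Since $\det K=1$, $R$ is an integer tangle and $K$ is the unknot.

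If the size is $3$, write $K=\num(R_{\beta_1/\alpha_1}+R_{\beta_2/\alpha_2}+R_{\beta_3/\alpha_3})$ with $\alpha_i\geq0$. Then
\begin{equation}
\label{eqn:det}
\beta_1\alpha_2\alpha_3+\alpha_1\beta_2\alpha_3+\alpha_1\alpha_2\beta_3=\pm1,
\end{equation}
so the $\alpha_i$ are pairwise coprime. If one of them is $0$, the other two are $1$. If one of them is $1$, the corresponding integer tangle can be absorbed into a neighbor, and $K$ has size $2$. So we assume that all $\alpha_i\geq2$.

Suppose that the $\alpha_i$ are $2,3,5$ in some order. Then (\ref{eqn:det}) determines each $\beta_i$ modulo $\alpha_i$, up to a common sign. By the classification of Montesinos knots \cite[Chapter 12]{bz}, $K$ is the $(-2,3,5)$-pretzel knot or its mirror image. This pretzel knot is the $(3,5)$-torus knot. Up to $t\mapsto t^{-1}$ its Jones polynomial is $t^{4}+t^{6}-t^{10}$, so $w(K)=\frac12(16+36-100)=-24$.

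For the remaining triples put $P=\alpha_1\alpha_2\alpha_3$ and $\sigma=\sum_i\alpha_i^{-2}$. Note that $\sigma<1$. We apply Proposition \ref{prop:sum}. By (\ref{eqn:det}) and (\ref{eqn:x01}),
\[
X_0=\pm\frac1P,\qquad E=\frac{1-\sigma}{2}>0 .
\]
In particular the last two terms of the formula for $w(K)$ are negative. We will show in Lemma \ref{lemma:rational} that $|x_2(R_{\beta_i/\alpha_i})|\leq\alpha_i/12$ and $w(\den(R_{\beta_i/\alpha_i}))\leq\alpha_i^{2}/4$. Therefore
\[
w(K)<-P^{2}\gamma,\qquad\text{where}\quad \gamma=\frac{(1-\sigma)^{2}}{8}-\frac1{12}\sum_i\frac{\alpha_i}{P}-\frac14\sum_i\frac{\alpha_i^{2}}{P^{2}} .
\]

Each $\alpha_i/P$ is the reciprocal of the product of the other two $\alpha_j$. So $\gamma$ is increasing in every variable as long as $\sigma<1$, and $P^{2}\gamma$ is increasing wherever in addition $\gamma>0$. After sorting, a pairwise coprime triple other than $(2,3,5)$ is termwise at least $(2,3,7)$ or at least $(3,4,5)$. At these two triples $P^{2}\gamma$ takes the values
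\[
\frac18\Bigl(\frac{1091}{42}\Bigr)^{2}-42-\frac{31}{2}>26,\qquad
\frac18\Bigl(\frac{2831}{60}\Bigr)^{2}-60-\frac{25}{2}>205 .
\]
Hence $w(K)<-24$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:negative}]
We show by induction on the size $n$ that every arborescent knot $K$ with $\det K=1$ satisfies (a), (b) or (c) of Proposition \ref{prop:Montesinos}. That proposition covers $n\leq3$.

Let $n\geq4$, and write $K=\num(T_1+T_2)$ as in Lemma \ref{lemma:shape} (iii). Since $\beta_1\alpha_2+\beta_2\alpha_1=\pm1$, both tangles are primitive. By (\ref{eqn:swap}) and (\ref{eqn:transfer}) we may arrange that $(\beta_2,\alpha_2)=(1,0)$. Then $\alpha_1=\pm1$. By (\ref{eqn:twist}) we may further arrange that $\beta_1=0$, without changing $(\beta_2,\alpha_2)$. These moves preserve the lengths $n_1$ and $n_2$. Put
\[
K_1=\den(T_1)=\num(T_1+R_\infty),\qquad K_2=\num(T_2)=\num(R_0+T_2).
\]
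These are knots of determinant one, of sizes $n_1+1<n$ and $n_2+1<n$. So the induction hypothesis applies to both, and in particular $w(K_i)\leq0$. By Theorem \ref{theorem:splice},
\begin{equation}
\label{eqn:step}
w(K)=w(K_1)+w(K_2)-a(T_1)\,a(T_2).
\end{equation}

If $a(T_1)a(T_2)\neq0$, then $w(K)\leq-144$ by Proposition \ref{prop:positive}, and (c) holds.

Suppose that $a(T_1)=0$. By Proposition \ref{prop:positive}, $T_1$ is $R_0$ with local knots $J,J'$. Then $K_1$ is a connected sum of $J$ and $J'$, and $K$ is a connected sum of $K_2$, $J$ and $J'$. There are three cases.
\begin{itemize}
\item[--] If $K_1$ is trivial, then so are $J$ and $J'$. Thus $K=K_2$.
\item[--] If $K_1$ and $K_2$ are both non-trivial, then $w(K)\leq-48$ by (\ref{eqn:step}).
\item[--] If only $K_2$ is trivial, then $w(K)=w(K_1)$. Either $K_1$ satisfies (c), and so does $K$, or $K_1$ satisfies (b). In the latter case $K_1$ is prime, so one of $J,J'$ is trivial and $K=K_1$.
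\end{itemize}
If $a(T_2)=0$, then $T_2$ is a locally knotted $R_\infty$, and the same argument applies with $K_1$ and $K_2$ exchanged. This completes the induction.

Finally, $V_K(-1)\equiv1\pmod 4$ for every knot, so $V_K(-1)=1$ when $\det K=1$. Hence $2w(K)=V_K''(-1)-V_K'(-1)-V_K'(-1)^{2}$, which gives the second form of the inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
If $V_K(t)=\pm t^{k}$, then $\det K=1$ and $w(K)=0$. So $K$ is trivial by Theorem \ref{theorem:negative}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:tangle}]
We have $[T]\doteq[R]$, so $T$ is primitive and $a(T)=a(R)=0$. By Proposition \ref{prop:positive}, $T$ is $R$ with local knots $J,J'$. Choose a rational tangle $S$ such that $\num(R+S)$ is the unknot. Then $\num(T+S)$ is an arborescent knot whose Jones polynomial is $\pm t^{k}$, so it is trivial by Theorem \ref{theorem:main}. It is also a connected sum of $J$ and $J'$. Hence $J$ and $J'$ are trivial.
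\end{proof}

\section{Some computations for rational tangles}

It remains to prove the two estimates used in Proposition \ref{prop:Montesinos}. The proofs in this section rely only on Section \ref{section:bracket}.

\begin{lemma}
\label{lemma:reciprocity}
For non-zero coprime integers $\alpha,\beta$,
\[
\alpha^{2}x_2(R_{\beta/\alpha})-\beta^{2}x_2(R_{-\alpha/\beta})=\frac{\alpha^{4}-5\alpha^{2}\beta^{2}+\beta^{4}+3}{12\alpha\beta}.
\]
\end{lemma}

\begin{proof}
Let $x=x(R_{\beta/\alpha})$ and $\tilde x=x(R_{-\alpha/\beta})$. The rotation $\rho$ replaces $N/D$ by $-D/N$, so
\[
\frac{e^{hx}-1}{\eta}\cdot\frac{e^{h\tilde x}-1}{\eta}=-1 .
\]
Applying $w$ and (\ref{eqn:basic}), we get
\[
\frac{x_2}{x_0}+\frac{\tilde x_2}{\tilde x_0}=\frac{x_1^{2}}{2x_0^{2}}+\frac{\tilde x_1^{2}}{2\tilde x_0^{2}}-\frac{x_1+\tilde x_1}{2}-\frac{x_0^{2}+\tilde x_0^{2}-2}{24}.
\]
By (\ref{eqn:x01}), $x_0=\beta/\alpha$, $\tilde x_0=-\alpha/\beta$, $x_1=\frac12(1-\alpha^{-2})$ and $\tilde x_1=\frac12(1-\beta^{-2})$. So $24\alpha^{2}\beta^{2}$ times the right-hand side equals
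\[
3(\alpha^{2}-1)^{2}+3(\beta^{2}-1)^{2}-6(2\alpha^{2}\beta^{2}-\alpha^{2}-\beta^{2})-(\alpha^{2}-\beta^{2})^{2}=2(\alpha^{4}-5\alpha^{2}\beta^{2}+\beta^{4}+3).
\]
The left-hand side is $(\alpha^{2}x_2-\beta^{2}\tilde x_2)/(\alpha\beta)$.
\end{proof}

\begin{remark}
Up to a constant factor, this is the reciprocity law of Apostol's generalized Dedekind sum $s_3$ \cite{ap}. For a rational tangle, $N/D$ is a reparametrization of the $q$-deformed rational number of Morier-Genoud and Ovsienko \cite{mo}. The first two derivatives of these numbers at $q=1$ were computed by Lasker \cite{la}. Lemma \ref{lemma:reciprocity} and the rational case of (\ref{eqn:x01}) are versions of his formulas.
\end{remark}

\begin{lemma}
\label{lemma:rational}
Let $R=R_{\beta/\alpha}$ with $\alpha\geq1$ and $\gcd(\alpha,\beta)=1$. Then
\[
|x_2(R)|\leq\frac{\alpha}{12},\qquad w\bigl(\den(R)\bigr)\leq\frac{\alpha^{2}}{4}.
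\]
\end{lemma}

\begin{proof}
We use induction on $\alpha$. If $\alpha=1$, both quantities are zero.

Let $\alpha\geq2$. Adding an integer tangle changes neither $x_2(R)$ nor $\den(R)$, so we may assume $1\leq|\beta|\leq\alpha/2$. The induction hypothesis then applies to $\tilde R=\rho R=R_{-\alpha/\beta}$.

In this range $\beta^{4}+3\leq5\alpha^{2}\beta^{2}\leq\frac54\alpha^{4}$. So the numerator in Lemma \ref{lemma:reciprocity} has absolute value at most $\alpha^{4}$. If $|\beta|=1$, then $x_2(\tilde R)=0$, and we get $|x_2(R)|\leq\alpha/12$. If $|\beta|\geq2$, then
\[
\alpha^{2}|x_2(R)|\leq\frac{|\beta|^{3}}{12}+\frac{\alpha^{3}}{24}\leq\frac{\alpha^{3}}{96}+\frac{\alpha^{3}}{24}<\frac{\alpha^{3}}{12}.
\]

For the second estimate we apply Proposition \ref{prop:sum} with $k=1$ to $\den(R)=\num(\tilde R)$. Here $X_0=-\alpha/\beta$ and $E=-\frac12(1+\beta^{-2})\geq-1$. Dropping the term $-E^{2}/(2X_0^{2})$, we obtain
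\begin{align*}
w\bigl(\den(R)\bigr)&\leq w\bigl(\den(\tilde R)\bigr)+\frac{|\beta|}{\alpha}|x_2(\tilde R)|+\frac12+\frac{\alpha^{2}}{24}\\
&\leq\frac{\beta^{2}}{4}+\frac{\beta^{2}}{12\alpha}+\frac12+\frac{\alpha^{2}}{24}
\leq\Bigl(\frac1{16}+\frac1{96}+\frac18+\frac1{24}\Bigr)\alpha^{2}<\frac{\alpha^{2}}4 .\qedhere
\end{align*}
\end{proof}

\begin{remark}
\label{remark:examples}
As a check, consider $\num(R_{-1/2}+R_{1/3}+R_{1/5})$. The formulas above give the following values.
\[
\begin{array}{|c|c|c|c|}\hline
R & R_{-1/2} & R_{1/3} & R_{1/5}\\ \hline
x_1(R) & 3/8 & 4/9 & 12/25\\ \hline
x_2(R) & 0 & 10/81 & 42/125\\ \hline
w(\den(R)) & 1/2 & 7/9 & 37/25\\ \hline
\end{array}
\]
With $X_0=1/30$, Proposition \ref{prop:sum} returns $w=-24$, in agreement with the Jones polynomial $t^{4}+t^{6}-t^{10}$.

In the same way the $(-2,3,7)$-pretzel knot has $w=-108$. The $(3,7)$-torus knot has Jones polynomial $t^{6}+t^{8}-t^{14}$, so it has $w=-48$. The double branched cover of each of these two knots is the Brieskorn sphere $\Sigma(2,3,7)$, up to orientation. So $w$ is not determined by the LMO invariant of the cover.
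\end{remark}

\end{document}
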